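\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}

\title[Trivial contact invariants in every finite cover]{Universally tight contact manifolds with trivial Ozsv\'ath--Szab\'o invariants in every finite cover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct infinitely many irreducible integral homology spheres, each carrying infinitely many universally tight contact structures whose Ozsv\'ath--Szab\'o invariants, twisted or not, vanish in every finite cover. In particular no finite cover is weakly symplectically fillable. Contact structures of this kind also exist on infinitely many hyperbolic homology spheres, and on a finite cover of every closed hyperbolic $3$--manifold.
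\end{abstract}

\maketitle

\section{Introduction}

The contact invariant of Ozsv\'ath and Szab\'o \cite{OS1} is zero for overtwisted contact structures, and its refinement with twisted coefficients is non zero for weakly symplectically fillable ones \cite{OS2}. Ghiggini \cite{Gh} showed that these invariants do not detect tightness. He found infinitely many Seifert rational homology spheres, each carrying infinitely many universally tight contact structures with trivial invariants. Several other sources of vanishing are now known. Giroux torsion kills the untwisted invariant \cite{GHV}, and torsion along a separating torus kills the twisted one \cite{GH}; this extends Ghiggini's theorem to all irreducible manifolds with a separating incompressible torus. Torsion free examples are due to Massot \cite{Ma} and Wendl \cite{We}, and hyperbolic ones to Baldwin and Etnyre \cite{BE} and to Conway, Kaloti and Kulkarni \cite{CKK}.

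These results leave open what happens to the twisted invariant in finite covers. A separating torus may lift to non separating ones, and twisting along those can preserve weak fillability \cite{NW}. Since a contact structure is universally tight exactly when all its finite covers are tight, one could hope that it then has a finite cover with non trivial invariant, or even a weakly fillable finite cover. We show that this is false; we know of no earlier counterexample.

Call a contact structure $\xi$ on a closed manifold $Y$ \emph{invisible} if, for every finite cover $Y'$ of $Y$, including $Y$ itself, the invariant of the pull-back of $\xi$ with coefficients in $\Z[H_2(Y')]$ is zero. The untwisted invariant and all the other twisted ones then vanish as well.

\begin{thm}\label{main}
There are infinitely many irreducible integral homology spheres, each of which carries infinitely many pairwise non isomorphic contact structures that are universally tight and invisible.
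\end{thm}

The manifolds in Theorem~\ref{main} are necessarily toroidal, because an atoroidal manifold has only finitely many tight contact structures \cite{CGH}. The vanishing, however, has nothing to do with tori, and it occurs in every commensurability class of closed hyperbolic manifolds.

\begin{thm}\label{hyp}
There is a universally tight invisible contact structure
\begin{enumerate}
\item on infinitely many hyperbolic integral homology spheres, and
\item on some finite cover of every closed oriented hyperbolic $3$--manifold.
\end{enumerate}
\end{thm}

The next statement follows from the non vanishing theorem of \cite{OS2} and the weak fillability of perturbations of taut foliations \cite{ET}.

\begin{cor}
No finite cover of a contact manifold from Theorem~\ref{main} or Theorem~\ref{hyp} is weakly symplectically fillable, or is an Eliashberg--Thurston perturbation of a taut foliation.
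\end{cor}

\begin{rem}
All our examples are hypertight and contain one explicit contact handlebody, modelled on a $9$--valent graph. In each finite cover of this handlebody the contact class lies in a Maslov degree where sutured Floer homology is zero, ultimately because $4<9/2$. The handlebody was suggested by the pinwheel criterion of Honda, Kazez and Mati\'c \cite{HKMp}, although the proofs do not use it. To close it up we use the Reeb flows of Colin and Honda \cite{CH}, and to distinguish the results we follow Bourgeois and Colin \cite{BC}. Theorem~\ref{hyp}(2) relies on a construction of Liu and Sun \cite{LS}.
\end{rem}

\section{Construction of a contact handlebody}\label{block}

Manifolds are oriented, and contact structures are positive and cooriented. A \emph{Liouville form} on a compact surface is a $1$--form $\beta$ with $d\beta>0$ which is positive along the boundary. A contact form is \emph{hypertight} if it has no contractible closed Reeb orbit. On a closed manifold such a form defines a tight contact structure \cite{Ho}. The same applies to its finite covers, so, as in \cite{Gh}, the structure is universally tight by residual finiteness of the fundamental group. For sutured manifolds we follow \cite{Ga}.

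Number $27$ points on the boundary of a round disc $D$ counterclockwise by $\Z/27$. To each of the nine \emph{labels} $i\in\{a_j,b_j,c_j : j\in\Z/3\}$ assign a triple $(p_i,q_i,r_i)$ of points:
\[
a_j\colon (2,8,14)+9j,\qquad b_j\colon (9,1,4)+9j,\qquad c_j\colon (3,6,25)+9j .
\]
Every point is used once, and every triple is in counterclockwise order. Let $A_i$ be the chord from $p_i$ to $q_i$, and $B_i$ the chord from $q_i$ to $r_i$. The $A_i$ are pairwise disjoint, and so are the $B_i$.

Prolong $A_i$ and $B_i$ slightly, so that they cross at $q_i$, and let $U_{ki}$ be the intersection number of $B_k$ with $A_i$, with signs normalised by $U_{ii}=1$. For $k\ne i$, look at the counterclockwise arc from $p_i$ to $q_i$. Then $U_{ki}$ is $1$ if this arc contains $q_k$ but not $r_k$, it is $-1$ if the arc contains $r_k$ but not $q_k$, and it is $0$ otherwise. In the standard basis $(e_i)$ the rows of $U$ are therefore
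\begin{equation}\label{rows}
\begin{aligned}
U_{b_j}&=e_{b_j}-e_{a_j}-e_{c_j},\\
U_{c_j}&=e_{c_j}+e_{a_j}-e_{b_j}+e_{b_{j-1}}-e_{a_{j-1}},\\
U_{a_j}&=-U_{c_{j+1}}.
\end{aligned}
\end{equation}

A \emph{labelled graph} is a finite connected graph $G$ without loops, with a bijection between the labels and the half-edges at each vertex. We denote by $\bar h$ the half-edge opposite to $h$. Take a copy $D_v$ of $D$ for each vertex $v$. A half-edge $h$ at $v$ determines, through its label, points $p_h,q_h,r_h$ and chords $A_h,B_h$ in $D_v$. We form an oriented surface $S=S(G)$ by attaching to these discs
\begin{itemize}
\item for each edge $\{h,\bar h\}$, a \emph{middle band} joining $q_h$ to $q_{\bar h}$, and
\item for each half-edge $h$, an \emph{outer band} joining $p_h$ to $r_{\bar h}$.
\end{itemize}
Collapsing the discs, and the three bands of each edge, gives a map $\rho\colon S\to G$.

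Let $\lambda_h$ be the simple closed curve which follows $A_h$, the middle band, $B_{\bar h}$, and the outer band of $h$. We position it as follows. Give both bands oriented coordinates $(s,y)\in[0,1]\times[-1,1]$, with $s=0$ on the disc containing $A_h$. Then $\lambda_h$ crosses each of them along a fixed graph $y=y(s)<0$, which is symmetric about $s=1/2$ and touches the side $y=-1$ only there, quadratically. On the middle band the coordinates used for $\bar h$ are $(1-s,-y)$. Since $(p_i,q_i,r_i)$ is counterclockwise, the chords can be separated at the points $q_i$ so that $\lambda_h$ and $\lambda_{\bar h}$ are disjoint. The only crossings among the curves are then the crossings of $B_k$ with $A_i$, $k\neq i$, in the discs.

The two points where $\lambda_h$ touches $\partial S$ cut it into an arc $\lambda_h^+\supset A_h$ and an arc $\lambda_h^-\supset B_{\bar h}$. The arcs $\lambda_h^+$ are pairwise disjoint, and so are the arcs $\lambda^-_h$. At both endpoints $\lambda_h^-$ lies to the right of $\lambda_h^+$.

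\begin{dfn}
$H(G)$ is the contact manifold of the partial open book \cite{HKMs} with page $S(G)$, basis arcs $\lambda_h^+$, and monodromy sending $\lambda_h^+$ to $\lambda_h^-$. That is, it is obtained from the tight product $S\times[-1,1]$ by attaching contact $2$--handles along the curves
\[ (\lambda_h^+\times\{1\})\cup(\partial\lambda_h^+\times[-1,1])\cup(\lambda_h^-\times\{-1\}). \]
\end{dfn}

Each $2$--handle cancels an outer band topologically, so $H(G)$ is a handlebody homotopy equivalent to $G$. Its connected finite covers are the contact manifolds $H(G')$, where $G'$ is a finite cover of $G$ with the induced labels.

For the rest of this section $G$ is the graph with two vertices and nine edges, each edge having the same label at both ends. We write $H=H(G)$.

\begin{prop}\label{V}
After adding a collar to $S$, there are a Liouville form $\beta$ on $S$ and a contact manifold $V$, obtained from $(S\times[-2,2],\,dz+\beta)$ by a surgery in the interior, such that:
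\begin{enumerate}
\item $V$ is a handlebody and contains $H$ as a contact submanifold;
\item $\rho$ induces a map $V\to G$ which sends every closed Reeb orbit to a non contractible loop.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\psi\geq0$ be a function supported in $(0,1)$, symmetric about $1/2$ and positive there, with $-\int\psi(s)y(s)\,ds=2$. Fix a Liouville form $\beta_0$ on $S$ and put
\[ \beta=\varepsilon\beta_0-\sum_{\text{bands}}\kappa\,\psi(s)\,y\,ds .\]
Here $\kappa=1$ on the middle bands, and on the outer band of $h$ the constant $\kappa=1+O(\varepsilon)$ is chosen so that $\int_{\lambda_h}\beta=0$. For small $\varepsilon>0$ this is a Liouville form. The curve $\lambda_h$ lifts to a Legendrian knot $\Lambda_h$ for $dz+\beta$. Up to errors $O(\varepsilon)$, we may take its height $z$ to be $1$ over $A_h$, $-1$ over $B_{\bar h}$, and $0$ at the two tangency points.

We claim that the link $\Lambda=\bigcup\Lambda_h$ is the system of attaching curves on the convex boundary of a product. Between consecutive tangency points the integral of $\beta$ along $\partial S$ is at least $1$. Hence there is a function $z_0$ on $\partial S$, with $dz_0+\beta>0$, which near each tangency point is constant and equal to the height of $\Lambda$ at that point. Near such a point $z$ is a decreasing function of $s$ along $\Lambda$. So $\Lambda$ lies on a surface $y+1=\phi(z)$, where $\phi$ has a non degenerate minimum at $z_0$, and $\lambda_h^+$ lifts to its upper sheet. Moreover at each crossing the arc $\lambda^+$ is higher than the arc $\lambda^-$. We can therefore extend these local models to a smooth closed surface, formed by the graphs of two functions $z_-<z_+$ on the interior of $S$ which meet along the graph of $z_0$, so that the graph of $z_\pm$ contains the lifts of the arcs $\lambda_h^\pm$. The Reeb field $\partial_z$ is transverse to this surface except along the graph of $z_0$, which is a positively transverse curve. Thus the surface is convex and bounds the tight product, and the claim is proved.

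Add a collar to $S$, and let $V$ be the result of contact $(+1)$--surgery on $\Lambda\subset S\times[-2,2]$. By Baldwin and Sivek \cite[Section~4.2.3]{BS}, contact $(+1)$--surgery on an interior parallel copy of the attaching curve of a contact $2$--handle gives the same manifold as attaching that handle and then a contact $1$--handle. This proves (1).

We use the model for the surgery given in \cite{FH} and \cite[Section~4]{Av}: one cuts along an arbitrarily thin annulus around $\Lambda_h$, transverse to $\partial_z$, and glues back by a Dehn twist. The Reeb trajectories remain vertical, except that a trajectory which reaches an annulus from below continues upwards from another point of the same annulus. Since $\rho$ maps each annulus into one closed edge, it induces a map on $V$.

A closed orbit consists of vertical segments from one annulus up to another, and these lie over the crossings. Hence the orbit reaches the annulus of $\Lambda_h$ over $A_h$, and leaves it over $B_{\bar h}$. In between, its image in $G$ traverses the edge from $h$ to $\bar h$. The next annulus is that of some $\Lambda_k$, with $k$ at the same vertex as $\bar h$. We have $k\neq\bar h$, because $\lambda_h$ and $\lambda_{\bar h}$ are disjoint. The image of the orbit is thus a non empty closed edge path without backtracking.
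\end{proof}

We regard $V$ as a sutured manifold with $R_\pm(V)=S\times\{\pm2\}$.

\begin{lemma}\label{taut}
$V$ is taut. In particular $\pi_1(S\times\{\pm 2\})\to\pi_1(V)$ is injective.
\end{lemma}

\begin{proof}
An irreducible sutured manifold with annular sutures which carries a tight contact structure is taut \cite[Theorem~1.1]{HKMt}. It is therefore enough to embed $V$ in a closed hypertight manifold. Let $\Sigma$ be the connected sum of a torus $T^2$ with the double of $S$, the sum being made in the mirror copy of $S$. Let $C\subset T^2$ be an essential annulus away from the sum. Extend $\beta$ to a Liouville form on $\Sigma\setminus\operatorname{int}C$. Extend $dz+\beta$ to $\Sigma\times\R/6\Z$ by a torus invariant contact form on $C\times\R/6\Z$, and perform the surgery on $\Lambda$.

The resulting manifold maps to $G$, by folding $\Sigma$ onto $S$, and to $T^2\times\R/6\Z$, by collapsing the double. A closed orbit over $C$ is linear, hence essential in $T^2\times\R/6\Z$. Any other closed orbit either winds positively around $\R/6\Z$, or stays in $V$ and is essential in $G$.
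\end{proof}

\section{Construction of the contact structures}\label{closed}

To embed $V$ in a homology sphere we need a topological lemma and a contact one. As in \cite{My}, a knot is \emph{excellent} if its exterior is irreducible, boundary irreducible, atoroidal and anannular. Every loop in a compact connected $3$--manifold without sphere boundary components is homotopic to an excellent knot \cite[Theorem~1.1]{My}.

\begin{lemma}\label{fill}
Let $X$ be a compact connected $3$--manifold with connected boundary, $H_2(X)=0$ and $H_1(X)$ free. Let $\gamma\subset\partial X$ be a curve which separates $\partial X$ into surfaces $R_\pm$ of the same positive genus. Then there are a handlebody $N_0$ with $\partial N_0=-\partial X$ and an excellent knot $K\subset N_0$ such that, for all large $k$, the result $N_k$ of $1/k$--surgery on $K$ has the following properties: $X\cup N_k$ is an integral homology sphere, $\partial N_k$ is incompressible, and $(N_k,\gamma)$ is taut.
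\end{lemma}

\begin{proof}
The map $H_1(\partial X)\to H_1(X)$ is onto, and its kernel $L$ is a Lagrangian direct summand. The Lagrangian complements of $L$ over $\Z$ are parametrised by symmetric integer matrices, so they are Zariski dense among all real Lagrangians. The real Lagrangians which meet both $H_1(R_+;\R)$ and $H_1(R_-;\R)$ trivially form a non empty Zariski open set. Choose a complement in this set, and a handlebody $N_0$ in which exactly this complement dies. Then $X\cup N_0$ is a homology sphere, and the inclusions $R_\pm\subset N_0$ are rational homology equivalences.

Let $K\subset N_0$ be an excellent null-homotopic knot. Both homological properties survive $1/k$--surgery on $K$. For large $k$ the manifold $N_k$ is hyperbolic with geodesic boundary by Thurston's Dehn surgery theorem, hence irreducible and boundary irreducible. Finally, an irreducible sutured manifold which is a rational homology product is taut \cite[Theorem~1.1]{FK}.
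\end{proof}

\begin{lemma}\label{form}
Let $N$ be a taut sutured manifold with connected boundary of positive genus and a single suture, and let $\ell>0$. There is $\eta>0$ with the following property. Fix coordinates $s\le0$, $\theta\in\R/\ell\Z$, $z\in[0,\eta]$ near the suture annulus $\{s=0\}$. Let $\beta_\pm$ be any Liouville forms on $R_\pm(N)$ which equal $e^sd\theta$ near the boundary. Then $N$ has a hypertight contact form which equals $dz+e^sd\theta$ near the annulus and restricts to $\beta_\pm$ on $R_\pm$, and whose Reeb field enters through $R_-$ and exits through $R_+$.
\end{lemma}

\begin{proof}
By Colin and Honda \cite[Th\'eor\`eme~4.3]{CH}, $N$ has a hypertight form whose Reeb field enters through $R_-$, exits through $R_+$ and foliates the annulus by intervals, and which is positive along $\partial R_\pm$. Pushing $R_\pm$ outwards along the Reeb flow by a function $k\ge0$ creates no closed orbit, and changes the induced form by $\pm dk$. After one such push and a rescaling, the form is $dz+e^sd\theta$ near the annulus, with $\theta\in\R/\ell\Z$ and $z\in[0,\eta]$ for some $\eta$. This defines $\eta$, and after an isotopy the coordinates are the given ones.

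Let $\beta^0$ be the form induced on $R_+$. By Moser's argument \cite[Lemme~5.1]{CH} there is a diffeomorphism $\varphi$ of $R_+$, isotopic to the identity relative to a collar of the boundary, with $\varphi^*\beta_+=\beta^0+dk$ and $k=0$ on the collar. On this collar put $u=e^s$. Choose a non increasing function $w(u)$ which is zero near $\partial R_+$ and is a large constant near the inner end. The shear $(u,\theta)\mapsto(u,\theta-w'(u))$ is isotopic to the identity relative to the boundary, and composing $\varphi$ with it adds $w-uw'$ to $k$. This makes $k\geq0$ everywhere, and keeps $k=0$ near the boundary. Now push $R_+$ outwards by $k$. The surface $R_-$ is treated in the same way.
\end{proof}

Attach to $S$ a connected surface $F$ of positive genus with boundary $-\partial S\sqcup\gamma$, and extend $\beta$ to a Liouville form on $\Sigma=S\cup F$. The contact manifold $W=V\cup(F\times[-2,2])$ is obtained topologically from $V$ by adding $1$--handles. It is taut, because it decomposes along product annuli into taut pieces \cite[Lemma~3.12]{Ga}. Apply Lemma~\ref{fill} to $(W,\gamma)$, and let $N=N_k$ for some large $k$. Glue $N$ to $W$ along $R_\pm$ only, leaving the two suture annuli free. The result $M$ is the exterior of a knot in the homology sphere $W\cup N$, with incompressible Seifert surface $\Sigma$. So $M$ is irreducible with incompressible boundary, and the groups $\pi_1(V)$ and $\pi_1(N)$ inject in $\pi_1(M)$.

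By Lemma~\ref{form} the contact form of $W$ extends to $M$. Every closed orbit lies in $V$, lies in $N$, or crosses $\Sigma$, and all crossings are positive. Hence the form is hypertight. Near $\partial M$ it is $f\,dx+g\,dy$, with $(x,y)\in\R^2/\Z^2$. Here $y$ runs along $\partial\Sigma$, $f>0$ is constant, and $g>0$ increases towards the boundary.

Let $M'$ be the exterior of a fibred hyperbolic knot in $S^3$. Give it a Thurston--Winkelnkemper contact form, whose Reeb field is positively transverse to the fibres. Near $\partial M'$ this form has the same description, and we name the coordinates there so that the roles of $x$ and $y$ are exchanged. Then
\[ Y=M\cup(T^2\times[0,1])\cup M' \]
is an irreducible integral homology sphere.

A form $f(t)\,dx+g(t)\,dy$ on $T^2\times[0,1]$ is contact if the plane curve $(f,g)$ turns counterclockwise about the origin. Its Reeb field is then tangent to the tori and points in the direction $(g',-f')$. For $n\geq1$ we choose the following curve. It starts upwards along the vertical line prescribed by $M$, until it meets a large circle centred at the origin. It follows this circle counterclockwise, passing $n$ times through the direction $(-1,-1)$. It leaves the circle in the first quadrant, and ends moving to the left along the horizontal line prescribed by $M'$. We round the two corners, keeping the Reeb direction in the first quadrant there.

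\begin{dfn}
$\xi_n$ is the contact structure on $Y$ defined by the resulting form.
\end{dfn}

\begin{thm}\label{ht}
Each $\xi_n$ is hypertight, hence universally tight, and contains $H$.
\end{thm}

\begin{proof}
Every closed orbit lies in one of the three pieces, is non contractible there, and the fundamental group of each piece injects in $\pi_1(Y)$.
\end{proof}

\section{Distinguishing the contact structures}

We use the method of Bourgeois and Colin \cite{BC}. For a hypertight contact structure, the cylindrical contact homology $HC^\delta$ in a free homotopy class $\delta$ depends only on the contact structure and on $\delta$; see also \cite{HN}. If the closed orbits in the class $\delta$ are simple and form $n$ Morse--Bott tori of the same period, then $HC^\delta$ has rank $2n$, as computed in \cite{BC}.

\begin{prop}\label{rank}
For $\delta=(-1,-1)\in\pi_1(T^2)$, the group $HC^\delta(Y,\xi_n)$ has rank $2n$.
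\end{prop}

\begin{proof}
Suppose that an element of $\pi_1(M)$ or $\pi_1(M')$ is conjugate to $\delta$ in the amalgamated product $\pi_1(Y)$. Then it is joined to $\delta$ by a chain of conjugations, each taking place in one factor, whose intermediate terms lie in $\pi_1(T^2)$. Since $M'$ is hyperbolic, $\delta$ is not conjugate in $\pi_1(M')$ to another element of $\pi_1(T^2)$. The same holds in $\pi_1(M)$. Indeed, by \cite{JS} two such elements would be multiples of the fibre of a Seifert piece, and they have the same non zero intersection number with $\Sigma$, so they would coincide. Hence the given element is conjugate to $\delta$ in its own factor.

The class $\delta$ has negative intersection number with $\Sigma$ and with the fibre of $M'$, while closed orbits in $M$ and $M'$ have non negative intersection number with these surfaces. So the orbits in the class $\delta$ are those of $T^2\times[0,1]$ with direction $(-1,-1)$. They form $n$ Morse--Bott tori in the circular part of the curve, all with the same period.
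\end{proof}

\begin{thm}\label{distinct}
The $\xi_n$ represent infinitely many isomorphism classes.
\end{thm}

\begin{proof}
The manifold $M'$ is a hyperbolic piece of the JSJ decomposition of $Y$, and it has finite mapping class group. Therefore the images of $\pm\delta$ under all diffeomorphisms of $Y$ form a finite set of free homotopy classes. If $\xi_n$ is isomorphic to $\xi_m$, then by Proposition~\ref{rank} the contact homology of $\xi_m$ has rank $2n$ in one of these classes. For fixed $m$ this allows only finitely many $n$.
\end{proof}

\section{Ozsv\'ath--Szab\'o contact invariants}\label{review}

We recall the facts needed for the computation. Sutured Floer homology is taken with integer coefficients.

Honda, Kazez and Mati\'c \cite{HKMs} associate to a contact manifold $(P,\xi)$ with convex boundary a class $EH(P)$, defined up to sign, in the sutured Floer homology $SFH(-P)$. A partial open book with page $S$, basis arcs $\lambda_h^+$ and image arcs $\lambda_h^-$ gives the following Heegaard diagram for $-P$. Attach a $1$--handle to $S$ at the endpoints of each $\lambda_h^+$. Close up $\lambda_h^+$ and $\lambda_h^-$ over this handle to curves $\alpha_h$ and $\beta_h$, which cross once in the handle, at a point $x_h$. Two opposite quadrants at $x_h$ are adjacent to the boundary of the Heegaard surface. The other two are \emph{terminal}: they can be corners of a disc ending at $x_h$. The generator $\mathbf x=\{x_h\}$ is a cycle and represents $EH(P)$. The arcs $\lambda_h^-$ may be isotoped relative to their endpoints.

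\begin{thm}[Honda--Kazez--Mati\'c \cite{HKMq}, Ghiggini--Honda \cite{GH}]\label{glue}
Let $P$ be a handlebody with convex boundary in a closed connected contact manifold $(Y,\xi)$. There is a map from $SFH(-P)$ to $\underline{\widehat{HF}}(-Y;\Z[H_2(Y)])$ which sends $EH(P)$ to the twisted contact invariant of $\xi$, up to a unit.
\end{thm}

No twisting appears in the source of this map, because $H_2(P)=0$. For the same reason the diagrams below have no periodic domains. Two generators in the same ${\rm Spin}^c$--structure are thus joined by a unique domain, and its Maslov index is the difference of their degrees. By Lipshitz's formula \cite{Li}, this index is the Euler measure of the domain plus its average multiplicities at the two generators. An embedded polygon with convex corners and no coordinate of the generators in its interior has index $1$. If it is a bigon or a rectangle, it contributes $\pm1$ to the differential.

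Finally, the sutured Floer homology of a ball is $\Z$ if the suture is connected, and is zero otherwise \cite[Propositions~9.4 and~9.18]{Ju}.

\section{Computation of the invariants}

We begin with a computation in the disc $D$. For a set $I$ of labels, consider the prolonged chords $A_i$ and $B_i$, $i\in I$, in a slightly larger disc, and close up each of them over a $1$--handle of its own. This is a balanced Heegaard diagram of a sutured ball, since each curve cancels its handle. Let $C(I)$ be its chain complex. We choose the orientation for which the wedge at $q_i$ between $A_i$ and $B_i$, pointing into $D$, is a terminal quadrant.

The generators of $C(I)$ are the permutations $\sigma$ of $I$ such that $B_k$ meets $A_{\sigma(k)}$ for all $k$. The identity corresponds to $\{q_i\}$, and we give it degree $0$. The Euler characteristic of $C(I)$ is $\pm\det U_I$, where $U_I$ is the principal submatrix of $U$ indexed by $I$. Therefore the homology of $C(I)$ is $\Z$ if $\det U_I\ne0$, and is zero otherwise.

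\begin{lemma}\label{local}
The homology of $C(I)$ vanishes in degrees less than $|I|-4$.
\end{lemma}

\begin{proof}
We may assume $\det U_I\neq0$. Arrange the labels in a cycle of length nine, in which the neighbouring pairs are $\{a_j,b_j\}$, $\{b_j,c_j\}$ and $\{a_j,c_{j+1}\}$.

Suppose first that $I$ contains no neighbouring pair. Then $|I|\leq4$. By \eqref{rows}, a generator fixes every $b_j\in I$, and it can move $c_j$ only to $a_j$, and $a_j$ only to $a_{j+1}$. So the identity is the only generator, unless $I=\{a_0,a_1,a_2\}$. In that case the rows of $U_I$ sum to zero, which is excluded. The homology thus lies in degree $0\geq|I|-4$.

Suppose now that $I$ contains a neighbouring pair. By \eqref{rows} the columns $a_j$ and $b_j$ of $U$ are opposite, and so are the rows $a_j$ and $c_{j+1}$. Hence the pair is some $\{b_j,c_j\}$, and $a_j,a_{j-1}\notin I$. The rows of $U_I$ are independent, and
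\[ U_{b_j}+U_{c_j}=e_{b_{j-1}}-e_{a_{j-1}},\qquad U_{b_j}+U_{c_j}-U_{b_{j-1}}=e_{c_{j-1}}. \]
The first equation forces $b_{j-1}\in I$, and the second then forces $c_{j-1}\in I$. Repeating this argument gives $I=\{b_0,c_0,b_1,c_1,b_2,c_2\}$.

For this set there are nine generators. Eight are the products of the transpositions $\tau_j=(b_j\;c_j)$, and the ninth is the $6$--cycle $\omega$ given by $b_j\mapsto c_j\mapsto b_{j-1}$. The four chords labelled $b_j$ and $c_j$ bound an empty rectangle, two of whose corners are the wedges at $q_{b_j}$ and $q_{c_j}$. It removes the factor $\tau_j$ from a product. So a product of $m$ transpositions has degree $m$, and $\partial\tau_0=\pm\mathrm{id}$. The chords $A_{b_j}$ and $B_{c_j}$, namely
\[ [1,9],\quad[7,15],\quad[10,18],\quad[16,24],\quad[19,27],\quad[25,6], \]
bound an empty convex hexagon, which connects $\tau_0\tau_1\tau_2$ and $\omega$. So $\omega$ has degree $3\pm1$. The Euler characteristic is $1-3+3-1+1=1$, hence the homology $\Z$ lies in an even degree. This degree is not negative, and it is not $0$ because the identity is a boundary. It is therefore at least $2=|I|-4$.
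\end{proof}

\begin{thm}\label{vanish}
$EH(H(G))=0$ for every labelled graph $G$.
\end{thm}

\begin{proof}
Consider the diagram of Section~\ref{review} for $H(G)$. For a half-edge $h$, the curve $\alpha_h$ contains $A_h$ and the curve $\beta_{\bar h}$ contains $B_h$. These two curves enter the middle band side by side. We push $\beta_{\bar h}$ across $\alpha_h$ there, creating two intersection points: the point $q_h$ at the end of the band, and a point $y_h$ further inside the band.

The middle band of an edge $e=\{h,\bar h\}$, together with the two handles attached to it, now contains the following regions. There is a rectangle $Q_e$ with corners $x_h,y_h,x_{\bar h},y_{\bar h}$. At each end there is a bigon, $O_h$ with corners $y_h,q_h$, and likewise $O_{\bar h}$. Every other region which meets a band or a handle is adjacent to the boundary of the Heegaard surface. In particular this holds for the second terminal quadrant at $x_h$, which opens into the outer band and reaches its side $y=1$. Domains are therefore supported in the rectangles $Q_e$, the bigons $O_h$, and the discs $D_v$.

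Opposite quadrants at a point have the same type. The corners of $Q_e$ at $x_h$ and $x_{\bar h}$ are terminal, so $Q_e$ goes from $\{y_h,y_{\bar h}\}$ to $\{x_h,x_{\bar h}\}$. The bigon $O_h$ is opposite to $Q_e$ at $y_h$, so it goes from $y_h$ to $q_h$. The wedge at $q_h$ inside the disc is opposite to $O_h$, so it is terminal, in agreement with the convention for $C(I)$.

\smallskip\noindent\emph{Generators.}
Let $\mathbf g$ be a generator in the ${\rm Spin}^c$--structure of $\mathbf x$, and consider the domain from $\mathbf g$ to $\mathbf x$. The only quadrant at $x_h$ which can have non zero multiplicity is $Q_e$. Its multiplicity is thus $0$ if $x_h\in\mathbf g$, and $1$ otherwise. The same holds at $x_{\bar h}$, so $\mathbf g$ contains both $x_h$ and $x_{\bar h}$, or neither. Let $E(\mathbf g)$ be the set of edges for which it contains neither.

Let $h$ be a half-edge at $v$ of an edge in $E(\mathbf g)$. Either $y_h\in\mathbf g$, or the coordinates of $\mathbf g$ on $\alpha_h$ and $\beta_{\bar h}$ both lie in $D_v$. Let $I_v$ be the set of half-edges at $v$ of the second kind, identified with their labels. The coordinates of $\mathbf g$ in $D_v$ form a generator $\sigma_v$ of $C(I_v)$.

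We can pass from $\mathbf g$ to $\mathbf x$ in three steps: replace each $\sigma_v$ by the identity, then replace each $q_h$ by $y_h$, and finally use the rectangles. So the domain from $\mathbf g$ to $\mathbf x$ is
\begin{equation}\label{domain}
\sum_v\mathcal D(\sigma_v)-\sum_v\sum_{h\in I_v}O_h+\sum_{e\in E(\mathbf g)}Q_e ,
\end{equation}
where $\mathcal D(\sigma_v)\subset D_v$ is the domain from $\sigma_v$ to the identity. At each step the remaining coordinates lie outside the domain being used, so the indices add. If $\mathbf x$ has degree $0$, we obtain
\begin{equation}\label{degree}
\deg\mathbf g=|E(\mathbf g)|+\sum_v\big(\deg\sigma_v-|I_v|\big).
\end{equation}

\smallskip\noindent\emph{The filtration.}
By \eqref{domain}, the domain from $\mathbf g$ to $\mathbf g'$ has multiplicity $-1$ on $O_h$ whenever $h$ belongs to $I_v(\mathbf g)$ but not to $I_v(\mathbf g')$. So the differential can only enlarge the sets $I_v$, and $\sum_v|I_v|$ filters the complex. The associated graded complex is a direct sum over the families $(I_v)$, and its differential counts the domains which avoid all the bigons.

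Fix a family $(I_v)$, and call an edge \emph{covered} if one of its halves belongs to some $I_v$. A covered edge lies in $E(\mathbf g)$ for every generator of this summand. An uncovered edge contributes either $\{y_h,y_{\bar h}\}$ or $\{x_h,x_{\bar h}\}$. The domains to be counted are supported in the discs $D_v$ and in the rectangles of the uncovered edges. These sets are pairwise disjoint, so a holomorphic curve of index one is non constant in only one of them. In $D_v$ its boundary lies on the chords with labels in $I_v$, because the coordinates on the other curves lie outside its domain. The summand is therefore the tensor product of the complexes $C(I_v)$ with one complex $\Z\xrightarrow{\pm1}\Z$ for each uncovered edge.

If some edge is uncovered, this tensor product is acyclic. Otherwise $E(\mathbf g)$ consists of all the edges. If $G$ has $m$ vertices, then it has $9m/2$ edges. By \eqref{degree}, Lemma~\ref{local} and the K\"unneth formula, the homology of the summand then lies in degrees at least
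\[ \frac{9m}2-4m=\frac m2>0 .\]
Hence $SFH(-H(G))$ vanishes in the ${\rm Spin}^c$--structure and degree of $\mathbf x$, and $\mathbf x$ is a boundary.
\end{proof}

\begin{cor}\label{invisible}
A closed connected contact manifold which contains $H$ is invisible.
\end{cor}

\begin{proof}
In a finite cover, any component of the preimage of $H$ is of the form $H(G')$. Apply Theorems~\ref{vanish} and~\ref{glue}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Combine Theorems~\ref{ht} and~\ref{distinct} with Corollary~\ref{invisible}. There are infinitely many choices for $M'$, and a closed manifold has only finitely many JSJ pieces, so we obtain infinitely many manifolds $Y$.
\end{proof}

\section{Further examples}

To obtain atoroidal examples we replace the Seifert surface $\Sigma$ by a branched surface transverse to the Reeb flow. This is in the spirit of Gabai and Oertel \cite{GO} and of Zung \cite{Zu}.

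Let now $F$ be any connected oriented surface with boundary $-\partial S\sqcup\gamma_1\sqcup\gamma_2\sqcup\gamma_3$, and put $\Sigma=S\cup F$. Fix $\ell>\int_{\partial S}\beta$. Extend $\beta$ to $\Sigma$, with $d\beta>0$, so that $\beta=e^sd\theta$, $\theta\in\R/\ell\Z$, near each $\gamma_i=\{s=0\}$. We require $\Sigma$ to lie on the side $s\le0$ of $\gamma_1$ and $\gamma_2$, and on the side $s\geq0$ of $\gamma_3$. The extension exists because the area $2\ell-\ell-\int_{\partial S}\beta$ which it gives to $F$ is positive.

Given $\eta>0$, choose a function $f\geq2$ on $\Sigma$ which equals $2$ on $S$ and near $\gamma_1\cup\gamma_2$, and equals $6+\eta$ near $\gamma_3$. Take the region $\{-2\le z\le f\}\subset\Sigma\times\R$ with the form $dz+\beta$, and perform the surgery on $\Lambda$. By vertical translations, glue the annulus over $\gamma_1$ to the top part, and the annulus over $\gamma_2$ to the bottom part, of the annulus over $\gamma_3$. Call the result $X_F$. Its topology does not depend on $\eta$.

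An annulus of height $\eta$ remains in $\partial X_F$, and we take its core $\gamma$ as a suture. The rest of the boundary consists of two surfaces, each a copy of $\Sigma$ with two boundary circles identified. The Reeb field enters through one and exits through the other. The induced forms $\beta$ and $\beta+df$ are Liouville, and equal $e^sd\theta$ near the boundary.

\begin{lemma}\label{X}
$X_F$ is irreducible, boundary irreducible and atoroidal, $H_2(X_F)=0$, $H_1(X_F)$ is free, and $(X_F,\gamma)$ is taut.
\end{lemma}

\begin{proof}
Vertical annuli cut $X_F$ into $V$, $F\times[-2,2]$, and a solid torus $J$ around the gluing region. They are product annuli, and $J$ inherits four longitudinal sutures. So $X_F$ is taut by Lemma~\ref{taut} and \cite[Lemma~3.12]{Ga}; in particular it is irreducible. It is homotopy equivalent to a graph with one $2$--cell, whose boundary runs algebraically $1+1-1$ times along the core of $J$. This gives the homology.

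No two boundary components of $F$ are homotopic. Hence an incompressible torus can be pushed off $F\times[-2,2]$, and then lies in a handlebody, which is impossible.

Choose a compressing disc which meets the annuli minimally, hence only in spanning arcs. An outermost arc would give a closed curve on the boundary of one piece which crosses the annuli exactly once. No such curve exists: the annuli separate top from bottom in the first two pieces, and in $\partial J$ they are three parallel essential annuli. So the disc misses the annuli. This is also impossible, because their complement in the boundary of each piece is incompressible.
\end{proof}

\begin{prop}\label{branch}
Let $Y=X_F\cup N$ be closed, and suppose that $\partial N$ is incompressible and $(N,\gamma)$ is taut. Then $Y$ carries a hypertight contact structure which contains $H$.
\end{prop}

\begin{proof}
Let $\eta$ be given by Lemma~\ref{form} for $N$ and $\ell$, and use it to construct $X_F$. By the same lemma the contact form extends to $Y$, and has no contractible orbit in $N$. The groups $\pi_1(X_F)$ and $\pi_1(N)$ inject in $\pi_1(Y)$.

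Push the bottom copy of $\Sigma$ slightly into $X_F$. Inside $J$, let the sheets ending at $\gamma_1$ and $\gamma_2$ run together and merge into the sheet starting at $\gamma_3$. This gives a branched surface $\mathcal B$, homeomorphic to $\Sigma$ with the three circles $\gamma_i$ identified, which is positively transverse to the Reeb field. By Lemma~\ref{taut} the group $\pi_1(X_F)$ is the amalgamated product of $\pi_1(\mathcal B)$ and $\pi_1(V)$ over $\pi_1(S)$. So both factors inject in $\pi_1(Y)$.

A closed orbit lies in $N$, lies in $V$, or crosses $\mathcal B$. In the first two cases it is non contractible. Suppose that a contractible orbit crosses $\mathcal B$, and lift it to a loop in the universal cover of $Y$. The loop meets a component $\widetilde{\mathcal B}$ of the preimage of $\mathcal B$. This component is simply connected, so it is a tree of copies of the universal cover of $\Sigma$, glued in threes along lines. We give these copies positive weights so that $w_1+w_2=w_3$ along every line, where $w_i$ is the weight on the side of $\gamma_i$. This can be done by induction along the tree, because at each new line only one of the three weights has already been chosen. The result is a locally finite real $2$--cycle. It has positive intersection number with a null-homologous loop, which is a contradiction.
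\end{proof}

\begin{proof}[Proof of Theorem~\ref{hyp}(1)]
Apply Lemma~\ref{fill} to $(X_F,\gamma)$. For large $k$ the homology sphere $X_F\cup N_k$ carries a hypertight invisible contact structure, by Proposition~\ref{branch} and Corollary~\ref{invisible}. The exterior of $K$ in $X_F\cup N_0$ is the union of $X_F$ and an anannular atoroidal manifold along an incompressible surface. By Lemma~\ref{X} it is irreducible and atoroidal, and it is not Seifert fibred. So it is hyperbolic, and by Thurston's Dehn surgery theorem the manifolds $X_F\cup N_k$ include infinitely many distinct hyperbolic ones.
\end{proof}

For the second part we use the main construction in the proof of the virtual domination theorem.

\begin{thm}[{Liu--Sun \cite[Section~3.2]{LS}, building on Sun \cite{Su}}]\label{LS}
Let $Y$ and $Q$ be closed oriented hyperbolic $3$--manifolds. Fix a triangulation of $Q$ by geodesic simplices, and the associated handle decomposition. Then $\pi_1(Y)$ has a convex cocompact subgroup whose convex core is homeomorphic to a manifold $Z$ of the following form. It is obtained from the union of the handles of index at most two by replacing each $2$--handle $\Delta\times[0,1]$ with $\Sigma_\Delta\times[0,1]$, where $\Sigma_\Delta$ is a connected orientable surface of positive genus with one boundary component.
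\end{thm}

\begin{proof}[Proof of Theorem~\ref{hyp}(2)]
Let $Y$ be a closed oriented hyperbolic manifold, and fix $X_0=X_{F_0}$ for some $F_0$. Choose a closed hyperbolic manifold $Q$ containing disjoint copies of $X_0$ and $-X_0$. For example, join them by $\partial X_0\times[0,1]$, and perform a generic surgery on an excellent knot in this product.

The manifold $X_0$ has a spine consisting of spines of the handlebodies $V$ and $J$, which are graphs, with the surface $F_0$ attached to them along its boundary. In the barycentric coordinates coming from the hyperboloid model, a rectilinear subdivision of a geodesic triangulation is again geodesic. After an isotopy we can therefore find a geodesic triangulation of $Q$ in which the spines of $X_0$ and $-X_0$ are subcomplexes. The handles corresponding to the simplices of one spine form a regular neighbourhood of it. The interiors of its triangles lie in $F_0$, so the replacement in Theorem~\ref{LS} only increases the genus of $F_0$. Thus $Z$ contains a copy of some $X_F$ and a copy of some $-X_{F'}$. Whichever orientation the convex core induces on $Z$, it contains a correctly oriented manifold of the form $X=X_F$.

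We obtain $Z$ from $X$ by adding $0$-- and $1$--handles, and then attaching thickened surfaces of positive genus along curves of infinite order. Hence $\pi_1(X)$ injects in $\pi_1(Z)$. Being finitely generated in a convex cocompact group of infinite covolume, it is convex cocompact by a theorem of Thurston. By Agol \cite{Ag} and Haglund and Wise \cite{HW}, such a subgroup of $\pi_1(Y)$ is separable and is a retract of a finite index subgroup. Using Scott's criterion \cite{Sc}, we find a finite cover $Y'$ of $Y$ in which $X$ embeds and whose fundamental group retracts onto $\pi_1(X)$. Since $X$ is aspherical, there is a retraction $r\colon Y'\to X$.

Put $N=Y'\setminus\operatorname{int}X$. It is irreducible. Its boundary is incompressible, because $\pi_1(\partial X)\to\pi_1(X)\to\pi_1(Y')$ is injective. Let $A$ be the suture annulus, and let $R=R_+\cup R_-$ be the rest of the boundary, with its sutured orientation. If a surface $R'\subset N$ is homologous to $R$ in $H_2(N,A)$, then $r|_{R'}$ is a singular surface homologous to $R$ in $H_2(X,A)$. The surface $R$ is norm minimising in $X$ by Lemma~\ref{X}. The singular Thurston norm equals the embedded one, by Gabai \cite[Corollary~6.18]{Ga} applied to the double of $X$ along $R$. Therefore $\chi_-(R')\geq\chi_-(R)$, and $(N,\gamma)$ is taut. Proposition~\ref{branch} and Corollary~\ref{invisible} complete the proof.
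\end{proof}

\section{Final considerations}

The proof of Theorem~\ref{vanish} can be read as a counting argument. Each edge has to be covered at one of its ends, and a vertex can pay for at most four edges without raising the degree. On a $9$--valent tree this is easy to arrange, since after choosing a root one edge per vertex suffices. On a finite $9$--valent graph it is impossible. The gap between the universal cover and the finite covers thus reflects the non amenability of the free group.

The passage to a cover in Theorem~\ref{hyp}(2) cannot be omitted, since there are hyperbolic surgeries on the figure-eight knot on which every tight contact structure is fillable \cite{CM}. We have not determined which manifolds themselves carry a universally tight invisible contact structure. In particular our constructions use a hyperbolic piece, and they leave the following question open.

\begin{question}
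Does every universally tight contact structure on a closed graph manifold have a weakly fillable finite cover?
\end{question}

\end{document}
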